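\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\n}{\mathbf n}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Accelerating transonic flows in general nozzles]{Global uniqueness and structural stability of accelerating transonic Euler flows in general nozzles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
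We prove that an accelerating transonic flow in a nozzle of arbitrary shape is the only weak solution of the steady compressible Euler equations for its boundary data, provided that the receiver pressure does not exceed its exit pressure. The competing solutions are merely bounded, with entropy at least, and Bernoulli's quantity at most, those of the reservoir. They may contain shocks, vortex sheets, stagnant regions and vacuum, and no closeness is assumed. For plane flows without force, acceleration means only that the speed increases along streamlines. In three dimensions the acceleration must also dominate the transverse shear. The proof rests on a hidden convexity: in the absence of force, the momentum flux of the flow is the unique minimizer of a convex problem, although the equations change type. We also obtain an $L^2$ stability estimate for all weak solutions, and we show that smooth uniformly accelerating potential flows in two and three dimensions persist under perturbations of the wall, the inflow and the force. No external force, symmetry or nearly one dimensional background is needed.
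\end{abstract}
\maketitle

\section{Introduction and main results}

We study steady flows of a polytropic gas through a nozzle $\Om\subset\R^d$, $d\ge2$. The density $\rho$, velocity $u$ and pressure $p$ satisfy
\begin{equation}\label{euler}
\dv(\rho u)=0,\qquad \dv T=\rho\na W,\qquad T:=\rho u\otimes u+pI,
\end{equation}
where $W\in C^2(\R^d)$ is the potential of an external force. The case $W=0$ is included. With $\ga>1$, the sound speed, the enthalpy and Bernoulli's quantity are given by
\[
c^2=\frac{\ga p}{\rho},\qquad h=\frac{c^2}{\ga-1},\qquad B=\tfrac12|u|^2+h-W .
\]
The system is closed either by $p=\rho^\ga$ (isentropic flow) or by the energy equation $\dv(\rho uB)=0$ (the full system). Our results apply to both.

The direct problem of nozzle theory asks for the flow when the walls, the reservoir and the receiver pressure are given. The one dimensional theory \cite{CF} predicts that at low receiver pressure there is exactly one flow, that it accelerates smoothly through the speed of sound, and that its mass flux is fixed by the nozzle. In several dimensions the equations change type across an unknown surface, and the problem goes back to Frankl \cite{F45,F59}; see also Bers \cite{Be}. Kuz'min \cite{K00,K02} solved perturbation problems for plane flows with positive acceleration, and Yuan and He \cite{YH} treated a model nozzle given by a Riemannian metric. Wang and Xin \cite{WaX} constructed plane transonic flows near sufficiently flat throats. They also showed that flows whose sonic curve is not orthogonal to the velocity are unstable under $C^1$ small changes of the wall. Smooth transonic flows of a quasi two dimensional model and of the Euler--Poisson system were obtained in \cite{WX23,BDX}.

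In three dimensions, Weng and Xin \cite{WX24} constructed irrotational and Beltrami transonic flows in straight cylinders, near a one dimensional flow driven by an external force. That paper is our starting point. Recently Weng and Yang \cite{WY} obtained spiral transonic flows with general small vorticity in annular cylinders, and Ohnawa and Suzuki \cite{OS} proved asymptotic stability for the quasi one dimensional model.

The multidimensional uniqueness theorems in these works hold within classes of regular solutions, usually in a small ball around a background flow. Uniqueness ``in the large'' for the classical direct problem is the subject of a note of Shifrin \cite{Sh}. We have not seen its text, and the special case of our result that compares two smooth plane potential flows may overlap with it. To our knowledge, no earlier result excludes that the same nozzle and reservoir carry a second, nonsmooth flow, for example one that separates from the wall and has a different mass flux. We exclude this here.

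Let $\Om$ be a bounded Lipschitz domain with outer normal $\n$, and write $u_n=u\cdot\n$. Its boundary is divided into an entrance $\Ga_0$, a wall $\Ga_w$ and an exit $\Ga_1$. The gas comes from a reservoir in which $p=\rho^\ga$ and $B=B_0$. A state $(\rho,u,p)$ at a point $x$ is \emph{admissible} if
\begin{equation}\label{adm}
\rho\ge0,\qquad p\ge\rho^\ga,\qquad \beta:=\rho(B_0+W)-\tfrac12\rho|u|^2-\tfrac{\ga}{\ga-1}\,p\ge0 .
\end{equation}
Thus the entropy has not decreased and $B$ has not increased. We put $u=0$ when $\rho=0$, so admissible states are bounded. The state is \emph{lossless} if $\rho>0$, $p=\rho^\ga$ and $\beta=0$. Given a tangential field $v_0$ on $\Ga_0$ and a receiver pressure $p_r\ge0$ on $\Ga_1$, the boundary conditions are
\begin{equation}\label{bc}
\begin{cases}
u_n=0&\text{on }\Ga_w,\\
\text{the state is lossless},\quad u-u_n\n=v_0,\quad -c\le u_n\le0&\text{on }\Ga_0,\\
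u_n\ge0,\quad\text{and}\quad p\le p_r\ \text{ wherever }\rho u_n^2<\ga p&\text{on }\Ga_1 .
\end{cases}
\end{equation}
The mass flux is not prescribed. The last line contains the usual requirement that $p=p_r$ where the outflow is subsonic, and it imposes nothing where the outflow is supersonic.

A bounded distributional solution of \eqref{euler} has weak normal traces $j,\tau\in L^\infty(\p\Om)$ of $\rho u$ and $T$ (see \cite{An}). They are characterized by
\begin{equation}\label{weak}
\int_\Om\rho u\cdot\na\zeta=\int_{\p\Om}j\zeta,\qquad
\int_\Om\big(T:\na Y+\rho\na W\cdot Y\big)=\int_{\p\Om}\tau\cdot Y
\end{equation}
for all Lipschitz $\zeta$ and $Y$. For $x\in\p\Om$, let $\mc C(x)$ be the closed convex hull of the fluxes $(\rho u_n,T\n)$ of all admissible states that satisfy \eqref{bc} at $x$.

\begin{definition}
An \emph{admissible weak solution} is a distributional solution of \eqref{euler} such that \eqref{adm} holds a.e.\ in $\Om$ and $(j,\tau)\in\mc C(x)$ a.e.\ on $\p\Om$.
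\end{definition}

This class contains every piecewise smooth entropy solution without recirculation, for either closure (Lemma \ref{entropy}). It also allows reverse flow, eddies and vacuum, as long as \eqref{adm} holds.

Next let $(\bar\rho,U,\bar p)$ be a Lipschitz solution of \eqref{euler} on $\overline\Om$ that is lossless everywhere and has $Q:=|U|>0$. Such a flow is irrotational or Beltrami, and its vorticity may be large. With $\bar M=Q/\bar c$, set
\[
a=\frac{U}{Q}\cdot\na Q,\qquad \mu=U\cdot\na\log\bar M^2,\qquad
\mc S(\xi)=a|\xi|^2+\xi\cdot(\xi\cdot\na)U\quad(\xi\perp U).
\]

\begin{definition}
The flow is an \emph{accelerating transonic flow} if $U_n=0$ on $\Ga_w$, $-\bar c\le U_n<0$ on $\Ga_0$, $U_n\ge\bar c$ on $\Ga_1$, and
\begin{equation}\label{acc}
a>0,\qquad \mu>0,\qquad \mc S(\xi)>0\ \text{ for all unit }\xi\perp U\qquad\text{a.e.\ in }\Om .
\end{equation}
It is \emph{uniformly accelerating} if these three quantities have a positive lower bound.
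\end{definition}

If $W=0$, then $\dv U=\bar M^2a$ and $\mu=(2+(\ga-1)\bar M^2)a$. For $d=2$ one also has $\mc S(\xi)=\bar M^2a|\xi|^2$, so \eqref{acc} says only that the speed increases along streamlines. For $d=3$ it asks in addition that the two principal strain rates orthogonal to $U$ differ by less than $(1+\bar M^2)a$.

Our first main result is the following.

\begin{theorem}\label{T1}
Let $(\bar\rho,U,\bar p)$ be an accelerating transonic flow in $\Om$ with tangential velocity $v_0$ on $\Ga_0$, and let $p_r\le\bar p$ on $\Ga_1$. Then every admissible weak solution equals $(\bar\rho,U,\bar p)$ a.e.\ in $\Om$.
\end{theorem}

In particular, a nozzle carries at most one accelerating transonic flow for given reservoir and inflow data, and the mass flux is determined by these data. There is a quantitative version, which allows rough walls and inflows with arbitrary vorticity.

\begin{theorem}\label{T2}
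Assume in addition that the flow is uniformly accelerating. Let $\chi$ be a $C^1$ diffeomorphism of $\R^d$, and let $(\rho,u,p)$ be any distributional solution of \eqref{euler} in $\chi(\Om)$ with $0\le\rho,p,|u|\le N$. Regard it and its traces as functions on $\overline\Om$ by composing with $\chi$, and set
\[
\epsilon=\|\chi-\mathrm{id}\|_{C^1}+\int_\Om\big[(\rho^\ga-p)_++(-\beta)_+\big]+\int_{\p\Om}\operatorname{dist}\big((j,\tau),\mc C(x)\big).
\]
Then, with $C$ depending only on $N$, $W$, $\Om$ and the flow $(\bar\rho,U,\bar p)$,
\[
\|\rho-\bar\rho\|_{L^2}+\|p-\bar p\|_{L^2}+\|\rho u\otimes u-\bar\rho\,U\otimes U\|_{L^2}\le C\sqrt\epsilon .
\]
\end{theorem}

Behind these theorems is a convex problem that involves only the data. Let $W=0$ and $v_0=0$. Denote by $P(q)$ the pressure of the lossless state of speed $q$, and by $c_*$ the speed at which this state is sonic. Let $\mc K$ be the convex hull of the tensors $T$ of all admissible states. Let $\mc A$ be the set of measurable $\sigma:\Om\to\mc K$ such that $\dv\sigma=0$ and the trace $\sigma\n$ is parallel to $\n$ on $\Ga_0\cup\Ga_w$. Define
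\[
\mc I(\sigma)=\int_{\Ga_0\cup\Ga_1}\ \sup_{V}\ \frac{V\cdot(\sigma\n-P(|V|)\n)}{|V|^2}\ \in(-\infty,+\infty].
\]
On $\Ga_0$ the supremum is over $V=-v\n$ with $0<v\le c_*$. On $\Ga_1$ it is over the velocities of lossless states with $V\cdot\n\ge c$. Both $\mc A$ and $\mc I$ are convex.

\begin{theorem}\label{T3}
Let $W=0$ and $v_0=0$. If $\Om$ carries an accelerating transonic flow, then its momentum flux $\bar T$ is the unique minimizer of $\mc I$ on $\mc A$, and $\mc I(\bar T)=0$.
\end{theorem}

Finally we turn to existence. Let $d\in\{2,3\}$, let $W$ be smooth, and let $U=\na\Phi\in C^\infty(\overline\Om)$ be a uniformly accelerating transonic flow. Assume that $\Om$ is a stream tube between two equipotential surfaces. Precisely, there are a smooth bounded domain $\E\subset\R^{d-1}$ and a diffeomorphism $\Psi:[0,L]\times\overline\E\to\overline\Om$ such that $\Phi(\Psi(t,y))=t$ and the curves $t\mapsto\Psi(t,y)$ are streamlines. The entrance is $\{t=0\}$, where $\bar M<1$. The exit is $\{t=L\}$, where $\bar M>1$. Fix a neighborhood $\mc O$ of the rim $\Psi(\{0\}\times\p\E)$.

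\begin{theorem}\label{T4}
There are $\epsilon_0,C>0$ with the following property. Let $\chi$ be a smooth diffeomorphism of $\R^d$, $\tilde W$ a smooth potential and $\varphi_*$ a smooth function on $\Ga_0$. Suppose that $\chi=\mathrm{id}$ and $\varphi_*=0$ in $\mc O$, and that
\[
\epsilon:=\|\chi-\mathrm{id}\|_{C^6}+\|\tilde W-W\|_{C^6}+\|\varphi_*\|_{C^6}\le\epsilon_0 .
\]
Then the nozzle $\chi(\Om)$, with force $\na\tilde W$, carries a uniformly accelerating transonic flow $\na\varphi$ such that $\varphi\circ\chi=\varphi_*$ on $\Ga_0$ and
\[
\|\varphi\circ\chi-\Phi\|_{W^{3,4}(\Om)}\le C\epsilon .
\]
Its sonic points form a $C^1$ graph over $\overline\E$. It is the only admissible weak solution for its data whenever $p_r$ does not exceed its exit pressure.
\end{theorem}

\begin{remark}
For the background flow $\bar u(x_1)e_1$ of \cite{WX24} one has $a=\bar u'>0$, $\mu=(\ga+1)\bar u'$ and $\mc S(\xi)=\bar u'|\xi|^2$. The irrotational and Beltrami flows constructed there are $C^1$ close to it. By Theorem \ref{T1} they are therefore unique among all admissible weak solutions. Theorem \ref{T4} replaces the straight cylinder and the one dimensional background by an arbitrary accelerating stream tube; for $d=2$ it is close to Kuz'min's results. Example \ref{ringleb} gives strongly curved nozzles without force to which all four theorems apply.
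\end{remark}

\begin{remark}
In Theorem \ref{T1} the bound $p_r\le\bar p$ cannot be relaxed (Proposition \ref{sharp}), and \eqref{acc} cannot be dropped (Example \ref{two}). We do not prove that every nozzle carries an accelerating flow. We do not know whether the condition on $\mc S$ is necessary when $d=3$. Reference flows with variable $B$ or entropy are not treated.
\end{remark}

The key step is to test the momentum equation with the field $X=U/|U|^2$. The resulting flux has a nonnegative divergence for \emph{every} admissible state, however far from the reference flow, and its boundary values have the opposite sign. The argument is in the spirit of the relative entropy method \cite{Da,Di}. The usual relative energy corresponds to testing with $U$ and needs a sign for the symmetric part of $\na U$, which fails in a convergent nozzle. For potential flows $X$ is differentiation with respect to the potential along streamlines, so our identity is a nonlinear form of the multiplier estimates in \cite{Fr,K02,WX24}. Theorem \ref{T3} resembles the limit analysis of perfectly plastic solids, with \eqref{adm} as the yield condition and $X$ as the collapse mechanism. A formal analogy between plane gas flow and plastic stress fields is due to Inoue and Hill \cite{Hi}.

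Section \ref{s2} contains the identity and the boundary inequalities, and Section \ref{s3} proves Theorems \ref{T1}--\ref{T3}. The linearized mixed type problem is solved in Section \ref{s4}, which ends with the proof of Theorem \ref{T4}. Section \ref{s5} gives the examples. The regularity at the rim is proved in the Appendix.

\section{The comparison identity and the boundary inequalities}\label{s2}

Given a lossless state $(\bar\rho,U,\bar p)$ and any state with $\rho,p\ge0$, put
\begin{equation}\label{R}
R:=\frac p{\ga-1}+\bar p-\rho\bar h
=\frac{p-\rho^\ga}{\ga-1}+\frac{\rho^\ga-\bar\rho^\ga-\ga\bar\rho^{\ga-1}(\rho-\bar\rho)}{\ga-1}.
\end{equation}
For admissible states $R\ge0$, with equality only if $\rho=\bar\rho$ and $p=\bar p$. Since $B_0+W=\frac12Q^2+\bar h$, we also have
\begin{equation}\label{beta}
\tfrac12\rho(|u|^2-Q^2)=-\beta+\rho\bar h-\tfrac\ga{\ga-1}p=-\beta-R-(p-\bar p).
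\end{equation}

\begin{lemma}\label{identity}
Let $(\bar\rho,U,\bar p)$ be a lossless Lipschitz solution with $Q>0$, and let $X=U/Q^2$. At a.e.\ point of $\Om$, every state $(\rho,u,p)$ satisfies
\begin{equation}\label{key}
Q^2\big[(T-\bar T):\na X+(\rho-\bar\rho)\na W\cdot X\big]=\mc D:=\rho\,\mc S(u_\perp)+2a\beta+\mu R,
\end{equation}
where $u_\perp$ is the component of $u$ orthogonal to $U$.
\end{lemma}

\begin{proof}
Let $e=U/Q$ and $\p_\xi=\xi\cdot\na$. The momentum equation and Bernoulli's law give $\p_UU=\na(W-\bar h)=Q\na Q$, that is, $\p_eU=\na Q$. Also $e\cdot\p_\xi U=\p_\xi Q$ for every $\xi$. Write $u=se+\xi$ with $\xi=u_\perp$. Since $Q^2\p_uX=\p_uU-2e\,\p_uQ$,
\[
Q^2u\cdot\p_uX=\big(as^2+2s\,\p_\xi Q+\xi\cdot\p_\xi U\big)-2s(as+\p_\xi Q)=\mc S(\xi)-a|u|^2 .
\]
The continuity equation gives $\p_U\bar h=-(\ga-1)\bar h\dv U$. Hence
\begin{gather*}
\mu=2a+(\ga-1)\dv U,\qquad Q^2\dv X=\dv U-2a,\\
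U\cdot\na W=aQ^2-(\ga-1)\bar h\dv U .
\end{gather*}
Using the first equality in \eqref{beta}, we obtain
\begin{align*}
Q^2(T:\na X+\rho\na W\cdot X)
&=\rho\mc S(\xi)-a\rho(|u|^2-Q^2)+(\dv U-2a)p-(\ga-1)\rho\bar h\dv U\\
&=\rho\mc S(\xi)+2a\beta+\mu\Big(\frac p{\ga-1}-\rho\bar h\Big).
\end{align*}
For the reference state the last line equals $-\mu\bar p$. Subtracting gives \eqref{key}.
\end{proof}

The boundary term that goes with \eqref{key} is the affine function
\[
E(j,\tau)=U\cdot(\tau-\bar T\n)-Q^2(j-\bar\rho U_n)=U\cdot(\tau-\bar p\n)-Q^2j .
\]
On the flux $(\rho u_n,T\n)$ of a state it takes the value
\begin{equation}\label{E}
E=\rho u_n\,U\cdot(u-U)+(p-\bar p)U_n .
\end{equation}
The next lemma is purely algebraic.

\begin{lemma}\label{bdry}
Let $(\bar\rho,U,\bar p)$ be lossless, $(\rho,u,p)$ admissible and $\n$ a unit vector. Then $E\le0$ in each of the following cases.
\begin{enumerate}
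\item[(i)] Both states are lossless and have the same tangential velocity, $-\bar c\le U_n<0$, and $-c\le u_n\le0$.
\item[(ii)] $U_n\ge\bar c$, $u_n\ge0$, and either $\rho u_n^2\ge\ga p$ or $p\le\bar p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Parametrize the lossless states with the given tangential velocity by $s=-u_n\ge0$. Then $p'(s)=-\rho s$, $(\rho s)'=\rho(1-s^2/c^2)$, and $s/c$ is increasing. With $\bar s=-U_n$ and $v=-u_n$,
\[
E=-\bar s\,\big[\rho v(v-\bar s)+p-\bar p\big]=-\bar s\int_{\bar s}^{v}(s-\bar s)\,\rho\Big(1-\frac{s^2}{c^2}\Big)\,ds\le0 .
\]

(ii) Let $\delta=u_n-U_n$. We use $2U\cdot(u-U)=|u|^2-Q^2-|u-U|^2$, together with \eqref{beta}, $\beta\ge0$ and $u_n\ge0$, to get
\begin{equation}\label{E2}
E\le-u_n\big(R+\tfrac12\rho\delta^2\big)-(p-\bar p)\delta .
\end{equation}
This is nonpositive if $(p-\bar p)\delta\ge0$. Two cases remain.

Suppose $x:=p/\bar p>1$, so that $\rho u_n^2\ge\ga p$. Since $\rho\le p^{1/\ga}$, we have $R\ge\bar pf(x)$, where
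\[
f(x)=\frac x{\ga-1}+1-\frac\ga{\ga-1}x^{1/\ga}.
\]
Here $f(1)=f'(1)=0$ and $\ga f''(x)=x^{1/\ga-2}\ge x^{-3}$ for $x\ge1$. Therefore $\ga f(x)\ge(x-1)^2/(2x)$, which gives $2\ga pR\ge(p-\bar p)^2$. Thus
\[
u_n\big(R+\tfrac12\rho\delta^2\big)\ge\sqrt{2\rho u_n^2R}\;|\delta|\ge(p-\bar p)|\delta|,
\]
and $E\le0$.

Suppose now that $p<\bar p$ and $\delta>0$. We may assume $\rho>0$, since otherwise $E=-\bar pU_n$. Then \eqref{E2} reads
\[
E\le\rho(U_n+\delta)\big(\bar h-h-\tfrac12\delta^2\big)-(\bar p-p)U_n,
\]
and we may assume that the first term is positive. That term increases if $(\rho,h)$ is replaced by $(\rho_1,h_1)$, where $\rho_1=p^{1/\ga}\ge\rho$ and $h_1=\frac{\ga p}{(\ga-1)\rho_1}\le h$. With $\Delta=\bar h-h_1>0$,
\[
(U_n+\delta)\big(\Delta-\tfrac12\delta^2\big)\le U_n\Delta+\delta\Delta-\tfrac12U_n\delta^2\le U_n\Big(\Delta+\frac{\Delta^2}{2\bar c^2}\Big).
\]
Along the isentrope, $dp/dh=\rho$ and $d^2p/dh^2=\rho/c^2\ge\rho_1/\bar c^2$ on $[h_1,\bar h]$. Taylor's formula gives $\bar p-p\ge\rho_1\big(\Delta+\Delta^2/(2\bar c^2)\big)$. Hence $E\le0$.
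\end{proof}

\section{Weak solutions and the proofs of Theorems \ref{T1}--\ref{T3}}\label{s3}

We first check that ordinary entropy solutions are admissible.

\begin{lemma}\label{entropy}
Let $(\rho,u,p)$ be a piecewise $C^1$ entropy solution of the isentropic or the full system, with $\rho>0$, which satisfies \eqref{bc}. Suppose that $u\cdot\na\omega>0$ a.e.\ for some $\omega\in C^1(\overline\Om)$. Then it is an admissible weak solution.
\end{lemma}

\begin{proof}
Let $\Theta$ be either $(B-B_0)_+$ or $(1-p\rho^{-\ga})_+$. It is constant along streamlines in the smooth regions. By the jump and entropy conditions, it does not increase when gas crosses a discontinuity. Thus $\dv(\rho u\Theta)\le0$. Moreover $\rho u_n\Theta\ge0$ on $\p\Om$ by \eqref{bc}. Testing with $\max\omega-\omega$ gives $\int_\Om\rho\Theta\,u\cdot\na\omega\le0$. So $\Theta=0$, which is \eqref{adm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
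Take $\zeta=1$ and $Y=X$ in \eqref{weak}, for the weak solution and for the reference flow, and subtract. Lemma \ref{identity} gives
\begin{equation}\label{main}
\int_\Om Q^{-2}\mc D=\int_{\p\Om}Q^{-2}E(j,\tau).
\end{equation}
For states that satisfy \eqref{bc}, we have $E=0$ on $\Ga_w$ by \eqref{E}, and $E\le0$ on $\Ga_0\cup\Ga_1$ by Lemma \ref{bdry}. Since $E$ is affine, $E\le0$ on all of $\mc C(x)$. On the other hand, each term of $\mc D$ is nonnegative by \eqref{adm} and \eqref{acc}. So both integrands in \eqref{main} vanish a.e.

From $R=0$ we get $\rho=\bar\rho$ and $p=\bar p$. Then $\beta=0$ gives $|u|=Q$, and $\mc S(u_\perp)=0$ gives $u=\pm U$ at a.e.\ point. In particular $T=\bar T$, so $\tau=\bar T\n$. Now $E=0$ gives $j=\bar\rho U_n$. Finally take $\zeta=Q$ in \eqref{weak}:
\[
0=\int_\Om\bar\rho\,(u-U)\cdot\na Q=-2\int_{\{u=-U\}}\bar\rho\,Qa .
\]
As $a>0$ a.e., it follows that $u=U$.
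\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We may assume that $\epsilon$ is small. Test in $\chi(\Om)$ with $1$ and $X\circ\chi^{-1}$, and change variables. This gives \eqref{main} with an error $O(\epsilon)$. Also $E(j,\tau)\le C\operatorname{dist}((j,\tau),\mc C(x))$. Hence $\int_\Om Q^{-2}\mc D\le C\epsilon$. The negative parts of $\beta$ and $p-\rho^\ga$ have integral at most $\epsilon$. The last fraction in \eqref{R} is at least $(\rho-\bar\rho)^2/C$ for $0\le\rho\le N$. Therefore
\[
\int_\Om\big(\rho|u_\perp|^2+(\rho-\bar\rho)^2+|p-\rho^\ga|+|\beta|\big)\le C\epsilon .
\]
All quantities are bounded, so this gives the estimates for $\rho$ and $p$. By \eqref{beta}, it also gives $\|\rho|u|^2-\bar\rho Q^2\|_{L^2}\le C\sqrt\epsilon$. It remains to note that $\big|\rho u\otimes u-\rho|u|^2e\otimes e\big|\le C\rho|u_\perp|$, where $e=U/Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
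For a.e.\ $x$, consider the affine function $\sigma\mapsto(\sigma-\bar T):\na X$. By Lemma \ref{identity} it is nonnegative on the tensors of admissible states and vanishes there only at $\bar T$. The same is then true on their convex hull $\mc K$. For $\sigma\in\mc A$, choose $V=U$ in the suprema. The wall contributes nothing and $\int_{\p\Om}\bar\rho U_n=0$, so
\[
\mc I(\sigma)\ge\int_{\p\Om}X\cdot(\sigma\n-\bar p\n)=\int_{\p\Om}X\cdot(\sigma-\bar T)\n=\int_\Om(\sigma-\bar T):\na X\ge0 .
\]
The last inequality is strict unless $\sigma=\bar T$.

Now apply Lemma \ref{bdry} with the roles exchanged: the reference state has velocity $V$, and the other state is $(\bar\rho,U,\bar p)$. This gives $|V|^{-2}V\cdot(\bar T\n-P(|V|)\n)\le\bar\rho U_n$ for every $V$ in the suprema. Hence $\mc I(\bar T)\le\int_{\p\Om}\bar\rho U_n=0$.
\end{proof}

\section{The linearized problem and the proof of Theorem \ref{T4}}\label{s4}

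\subsection{Reformulation}
We work in $D=(0,L)\times\E$, with coordinates $z=(t,y)$ and lateral boundary $S=(0,L)\times\p\E$. The normal to $S$ is $\nu$. The index $0$ refers to $t$, and $i,k$ refer to $y$. From now on $\na$ and $\dv$ are taken in $z$, and $\|\cdot\|$ is the $L^2(D)$ norm.

Let $g$ be the Euclidean metric pulled back by $\chi\circ\Psi$. Put $m(z,\xi)=\sqrt{\det g}\,\rho(z,\xi)\,g^{-1}\xi$, where $\rho(z,\xi)$ is the lossless density for the squared speed $\xi\cdot g^{-1}\xi$ and the potential $\tilde W$. We must solve
\begin{equation}\label{pot}
\dv m(z,\na\varphi)=0\ \text{ in }D,\qquad\varphi=\varphi_*\ \text{ at }t=0,\qquad \nu\cdot g^{-1}\na\varphi=0\ \text{ on }S .
\end{equation}
The linearization has the symmetric matrix
\[
\mathsf A(z,\xi)=\p_\xi m=\sqrt{\det g}\,\rho\,\big(g^{-1}-c^{-2}(g^{-1}\xi)\otimes(g^{-1}\xi)\big).
\]

For $\epsilon=0$ the solution is $\varphi=t$. In this case $\p_t\Psi=X$ and $g=Q^{-2}dt^2+g'$, where $g'$ is the metric of the cross sections. The continuity equation says that $\varpi=\sqrt{\det g}\,\bar\rho Q^2$ is independent of $t$. Hence the background matrix is
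\[
\bar A=\varpi(y)\begin{pmatrix}1-\bar M^2&0\\0&(Q^2g')^{-1}\end{pmatrix}.
\]
We have $\p_t\bar M^2=\bar M^2\mu/Q^2$. For $\xi=\xi^i\p_i\Psi$ with constant $\xi^i$, the vector $\p_t\xi$ is the derivative of $X$ along $\xi$, so $\p_t(Q^2|\xi|^2)=2\mc S(\xi)$. Thus \eqref{acc} implies that \emph{$\p_t\bar A$ is negative definite}. This is the structure that replaces the one dimensional background.

Fix $\ell>0$ so small that $\bar M<1$ for $t\le4\ell$ and $\Psi([0,4\ell]\times\p\E)\subset\mc O$. Choose $\varrho\in C^\infty(\overline\E)$ with $\varrho=0$ and $\na\varrho=\nu$ on $\p\E$, supported in a thin collar to which $\nu$ is extended. The function
\[
\varphi_0=t+\varphi_*(y)-\varrho\,\frac{g^{0i}\nu_i}{g^{ik}\nu_i\nu_k}
\]
satisfies both boundary conditions in \eqref{pot}, equals $t$ near the rim, and has $\|\varphi_0-t\|_{C^5}\le C\epsilon$. Set
\[
A^\circ=\mathsf A(z,\na\varphi_0),\qquad \mc L^\circ=\dv(A^\circ\na\,\cdot\,),\qquad
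F(z,\xi)=(\dv A^\circ)\cdot\xi-\dv_z\big[m(z,\na\varphi_0(z)+\xi)\big].
\]
Then $\p_\xi F(z,0)=0$ and $\|F(\cdot,0)\|_{C^3}\le C\epsilon$. For $\varphi=\varphi_0+\phi$, the equation in \eqref{pot} becomes
\[
\mc L^\circ\phi+\big(\mathsf A(z,\na\varphi_0+\na\phi)-A^\circ\big):\na^2\phi=F(z,\na\phi).
\]

With $D_\ell=D\cap\{t>\ell\}$, we use the norms
\[
\|\phi\|_{\mc Z}=\|\phi\|_{W^{3,4}(D)}+\|\phi\|_{H^4(D_\ell)},\qquad
\|f\|_{\mc Y}=\|f\|_{W^{2,4}(D)}+\|f\|_{H^3(D_\ell)} .
\]
Since $d\le3$, the space $\mc Y$ is an algebra contained in $C^1(\overline D)$, and $H^4\subset W^{3,4}$. Let $\Xi_\delta$ be the set of $\hat\phi\in C^\infty((0,L]\times\overline\E)$ with $\|\hat\phi\|_{\mc Z}\le\delta$ that satisfy the homogeneous boundary conditions below. For $\hat\phi\in\Xi_\delta$, put $A=\mathsf A(z,\na\varphi_0+\na\hat\phi)$ and consider
\begin{equation}\label{lin}
\begin{cases}
\mc L\phi:=\mc L^\circ\phi+(A-A^\circ):\na^2\phi=f&\text{in }D,\\
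\phi=0\ \text{ at }t=0,\qquad \nu\cdot g^{-1}\na\phi=0&\text{on }S .
\end{cases}
\end{equation}
Note that $\mc L\phi=\dv(A\na\phi)+b\cdot\na\phi$ with $b=\dv(A^\circ-A)$.

Throughout, $\epsilon\le\delta$ and $\delta$ is small. There is $\kappa>0$, independent of $\delta$, such that the following hold.
\begin{enumerate}
\item[(A1)] $A_t\le-2\kappa I$, $A^\circ_t\le0$ and $(A^{ik})\ge\kappa I$ in $D$. Moreover $A\ge\kappa I$ for $t\le4\ell$, and $A^{00}\le-\kappa$ near $t=L$.
\item[(A2)] On $S$, the vector $A^\circ\nu$ is a positive multiple of $g^{-1}\nu$, and $A\nu=\lambda A^\circ\nu$. Here $\lambda=\rho(z,\na\varphi_0+\na\hat\phi)/\rho(z,\na\varphi_0)$.
\item[(A3)] $A^{0i}=0$ on $\{t=0\}$ near the rim, and $A^{0i}\nu_i=0$ on $S\cap\{t\le4\ell\}$.
\item[(A4)] $\|A-A^\circ\|_{\mc Y}+\|\lambda-1\|_{\mc Y}+\|b\|_{L^\infty}\le C\delta$.
\end{enumerate}
Indeed, (A4) is the usual composition estimate, and (A1) follows because $A$ and $A^\circ$ are $C^1$ close to $\bar A$. Property (A2) holds because the velocity is tangent to $S$. For (A3), use that $g^{0i}=0$ in $\mc O$ and that $\varphi_0+\hat\phi=0$ on $\{t=0\}$ near the rim. By (A2), the wall condition in \eqref{lin} is the conormal condition for both $A$ and $A^\circ$.

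\subsection{Weak solutions}
A test function is a $\zeta\in H^1(D)$ that vanishes at $t=0$ and $t=L$. A weak solution of \eqref{lin} is a $\phi\in H^1(D)$, vanishing at $t=0$, such that for all test functions
\[
\mathfrak a(\phi,\zeta):=\int_D\big(A\na\phi\cdot\na\zeta-\zeta\,b\cdot\na\phi\big)=-\int_Df\zeta .
\]

\begin{lemma}\label{H1}
For $f\in L^2(D)$ there is a weak solution with $\|\phi\|_{H^1}\le C\|f\|$. Every $H^2$ solution satisfies the same estimate.
\end{lemma}

\begin{proof}
If $v,v_t\in H^1(D)$, then by (A1) and (A4)
\begin{equation}\label{coer}
\mathfrak a(v,v_t)\ge\frac\kappa2\|\na v\|^2+\frac12\Big[\int_\E A\na v\cdot\na v\Big]_{t=0}^{t=L}.
\end{equation}
Let $v=\int_0^t\zeta\,dt'$, where $\zeta$ is a test function. Then $\na v=0$ at $t=0$ and $v_t=0$ at $t=L$. So the bracket is nonnegative, and $\mathfrak a(v,v_t)\ge\|v\|_{H^1}^2/C$. (Integrated test functions are a standard device for mixed type equations; cf.\ \cite{LMP}.)

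We use Lions' form of the Lax--Milgram lemma \cite[Ch.~III]{Li}. Let $V$ be a subspace of a Hilbert space $H$, and let $\mathfrak b$ be a bilinear form on $H\times V$, continuous in its first argument, with $\mathfrak b(v,v)\ge\alpha\|v\|_H^2$ on $V$. Then every bounded functional $\Lambda$ on $V$ equals $\mathfrak b(\phi,\cdot)$ for some $\phi\in H$ with $\|\phi\|_H\le\|\Lambda\|/\alpha$. Taking $\mathfrak b(\phi,v)=\mathfrak a(\phi,v_t)$ and $\Lambda(v)=-\int_Dfv_t$ proves existence.

For an $H^2$ solution, multiply the equation by $-\phi_t$ and use \eqref{coer}:
\[
-\int_Df\phi_t\ge\frac\kappa2\|\na\phi\|^2+\frac12\Big[\int_\E\big(A^{ik}\phi_i\phi_k-A^{00}\phi_t^2\big)\Big]_{t=0}^{t=L}.
\]
The bracket is nonnegative by (A1), since $\phi_i=0$ at $t=0$.
\end{proof}

The next inequality requires no second derivatives.

\begin{lemma}\label{energy}
Let $w\in H^1(D)$ and $G,G_t,f\in L^2(D)$, with $w$ and $G$ vanishing near $t=0$. If $\int_D(A\na w+G)\cdot\na\zeta=-\int_Df\zeta$ for all test functions $\zeta$, then
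\[
\kappa\|\na w\|^2\le\int_D\big(G_t\cdot\na w-fw_t\big)+C\|G\|\,\|G_t\| .
\]
\end{lemma}

\begin{proof}
Let $\eta(t)$ be a smooth nonincreasing cutoff that falls from $1$ to $0$ inside a short interval just before $L$. Take $\zeta=\eta D_sw$, where $D_sw=(w(t+s)-w(t-s))/(2s)$. By the symmetry of $A$,
\[
\int_D\eta A\na w\cdot D_s\na w=-\frac12\int_D\frac{(\eta A)(t+s)-(\eta A)(t)}{s}\,\na w(t)\cdot\na w(t+s).
\]
In the term $\int_D\eta G\cdot D_s\na w$, move the difference quotient onto $\eta G$. Letting $s\to0$ gives
\[
\int_D\eta\Big(-\tfrac12A_t\na w\cdot\na w-G_t\cdot\na w+fw_t\Big)
+\int_D|\eta'|\Big(\tfrac12A^{ik}w_iw_k-\tfrac12A^{00}w_t^2+G^iw_i\Big)=0 .
\]
By (A1), the second integral is at least $-C\sup_t\|G(t)\|_{L^2(\E)}^2\ge-2C\|G\|\|G_t\|$. Now let $\eta\to1$.
\end{proof}

\subsection{Regularity and the $H^4$ estimate}
Fix a smooth $\eta_0(t)$ that vanishes for $t\le3\ell/2$ and equals $1$ for $t\ge2\ell$. If $\phi$ is a weak solution of \eqref{lin}, then by (A3) the function $\psi=\eta_0\phi$ is a weak solution with right side
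\[
f_1=\eta_0f+[\mc L,\eta_0]\phi .
\]

\begin{lemma}\label{smooth}
If $f\in L^2(D)$ is smooth on $(0,L]\times\overline\E$, then so is every weak solution.
\end{lemma}

\begin{proof}
Elliptic regularity gives smoothness for $0<t<4\ell$, so $f_1$ is smooth. We show by induction that $\p_t^r\psi\in H^1(D)$ for all $r$. Suppose that this holds up to order $r$. Then $w=\p_t^r\psi$ satisfies
\[
\dv(A\na w+G)=f_2-b\cdot\na w
\]
in the weak sense of Lemma \ref{energy}, where $G=[\p_t^r,A]\na\psi$ and $f_2=\p_t^rf_1-[\p_t^r,b]\cdot\na\psi$. By the induction hypothesis, $\p_tf_2\in L^2$ and $G_t=rA_t\na w+G'$ with $G',G'_t\in L^2$.

For $s>0$ let $Jv(t)=s^{-1}\int_0^te^{-(t-t')/s}v(t')\,dt'$. Thus $J$ inverts $1+s\p_t$, is a contraction on $L^2(D)$, and preserves the weak formulation. For a smooth coefficient $K$, applying $\p_tJ$ to $KV=(1+s\p_t)(KJV)-sK_tJV$ gives
\begin{equation}\label{J}
\p_tJ(KV)=K\,\p_tJV+J(K_tJV).
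\end{equation}
Hence $v=\p_tJw=(w-Jw)/s\in H^1$ satisfies $\dv(A\na v+\tilde G)=\tilde f$, where
\[
\tilde G=J\big(A_tJ\na w+rA_t\na w+G'\big),\qquad\tilde f=-b\cdot\na v+O(1).
\]
Here $O(1)$ denotes terms bounded in $L^2$ uniformly in $s$. We have $\tilde G=O(1)$, and \eqref{J} gives
\[
\tilde G_t=A_tJ\na v+rA_t\na v+O(1).
\]
Put $V=J\na v$, so that $\na v=V+sV_t$. For small $s$,
\[
\int_DA_tV\cdot\na v=\int_D\Big(A_t-\frac s2A_{tt}\Big)V\cdot V+\frac s2\int_{\{t=L\}}A_tV\cdot V\le0 .
\]
Lemma \ref{energy} now yields $\kappa\|\na v\|^2\le C\delta\|\na v\|^2+C_r(1+\|\na v\|)$, with $C$ independent of $r$. So $v$ is bounded in $H^1$ as $s\to0$. Since $v\to w_t$ in $L^2$, we get $w_t\in H^1$, which completes the induction.

On each cross section, $\psi$ solves a conormal problem for the elliptic operator $\p_i(A^{ik}\p_k\,\cdot\,)$. If all $t$-derivatives of $\psi$ lie in $L^2_tH^l_y$ for some $l\ge1$, this problem shows that they lie in $L^2_tH^{l+1}_y$. Therefore $\psi$ is smooth.
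\end{proof}

\begin{lemma}\label{H4}
If $f\in\mc Y$ is smooth on $(0,L]\times\overline\E$, then the solution from Lemma \ref{H1} satisfies $\|\phi\|_{\mc Z}\le C\|f\|_{\mc Y}$, with $C$ independent of $\hat\phi$, $\epsilon$ and $\delta$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Lemmas \ref{H1} and \ref{rim} bound $\phi$ in $W^{3,4}(D\cap\{t<3\ell\})$ by $C\|f\|_{\mc Y}$. Let $\theta(t)$ be a cutoff supported in $(\ell/2,3\ell)$ and equal to $1$ on $[\ell,2\ell]$. Then
\[
\mc L^\circ(\theta\phi)=\theta f+[\mc L,\theta]\phi-(A-A^\circ):\na^2(\theta\phi).
\]
Since $H^2$ is an algebra, the elliptic $H^4$ estimate gives $\|\theta\phi\|_{H^4}\le C\|f\|_{\mc Y}+C\delta\|\theta\phi\|_{H^4}$. Absorbing the last term, we find
\[
\|\theta\phi\|_{H^4}+\|f_1\|_{H^3}\le C\|f\|_{\mc Y}.
\]

{\bf Step 2.} Let $w=\p_t^3\psi$ and $G=\lambda[\p_t^3,A^\circ]\na\psi$. By (A2),
\[
(A\na w+G)\cdot\nu=\lambda\,\p_t^3(A^\circ\na\psi\cdot\nu)=0\quad\text{on }S .
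\]
Moreover,
\[
A\na w+G=\p_t^3(A^\circ\na\psi)+(A-A^\circ)\na w+(\lambda-1)[\p_t^3,A^\circ]\na\psi .
\]
Take the divergence and use $\mc L\psi=f_1$. The fifth derivatives of $\psi$ cancel, and
\[
\dv(A\na w+G)=\p_t^3f_1-[\p_t^3,A-A^\circ]:\na^2\psi+O(\delta\|\psi\|_{H^4})\quad\text{in }L^2 .
\]
The commutator is also $O(\delta\|\psi\|_{H^4})$, by (A4) and the inclusions $H^2\cdot L^2\subset L^2$ and $H^1\cdot H^1\subset L^2$. Next, $\|G\|\le C\|\psi\|_{H^3}$ and
\[
G_t=3A^\circ_t\na w+O\big(\|\psi\|_{H^3}+\delta\|\psi\|_{H^4}\big).
\]
As $A_t^\circ\le0$, Lemma \ref{energy} gives
\begin{equation}\label{top}
\|\na\p_t^3\psi\|\le C\big(\|f_1\|_{H^3}+\|\psi\|_{H^3}+\delta\|\psi\|_{H^4}\big).
\end{equation}

{\bf Step 3.} Apply $\p_t^r$ to $\mc L^\circ\psi=f_1-(A-A^\circ):\na^2\psi$ and to $A^\circ\na\psi\cdot\nu=0$. For $r=2,1,0$, the elliptic estimate on the cross sections gives
\begin{align*}
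\|\p_t^r\psi\|_{L^2_tH^{4-r}_y}\le C\big(&\|\p_t^{r+1}\psi\|_{L^2_tH_y^{3-r}}+\|\p_t^{r+2}\psi\|_{L^2_tH_y^{2-r}}\\
&+\|f_1\|_{H^2}+\|\psi\|_{H^3}+\delta\|\psi\|_{H^4}\big).
\end{align*}
Thus $\|\psi\|_{H^4}$ is bounded by a multiple of the right side of \eqref{top}. It is finite by Lemma \ref{smooth}. Interpolate $H^3$ between $H^1$ and $H^4$, absorb, and use Lemma \ref{H1}. We obtain $\|\psi\|_{H^4}\le C\|f\|_{\mc Y}$. Together with Step 1, this proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}
For $\hat\phi\in\Xi_\delta$, let $\mc T\hat\phi$ be the solution of \eqref{lin} with $f=F(z,\na\hat\phi)$. By Lemmas \ref{smooth} and \ref{H4}, it is smooth for $t>0$ and
\[
\|\mc T\hat\phi\|_{\mc Z}\le C_1(\epsilon+\delta^2)
\]
for some $C_1\ge1$. With $\delta=2C_1\epsilon$ and $\epsilon$ small, $\mc T$ maps $\Xi_\delta$ into itself.

Let $\phi_l=\mc T\hat\phi_l$ for $l=1,2$, with corresponding operators $\mc L_l$ and matrices $A_l$. Then
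\[
\mc L_1(\phi_1-\phi_2)=F(z,\na\hat\phi_1)-F(z,\na\hat\phi_2)-(A_1-A_2):\na^2\phi_2 .
\]
Since $\p_\xi F(z,0)=0$ and $\|\na^2\phi_2\|_{L^\infty}\le C\delta$, Lemma \ref{H1} gives
\[
\|\phi_1-\phi_2\|_{H^1}\le C\delta\|\hat\phi_1-\hat\phi_2\|_{H^1}.
\]
So the iterates $\mc T^l0$ converge in $H^1$. They are bounded in $W^{3,4}$, and therefore they converge in $C^2(\overline D)$. The limit $\phi$ satisfies $\|\phi\|_{W^{3,4}}\le\delta$, and $\varphi=\varphi_0+\phi$ solves \eqref{pot}.

The resulting velocity is $C^1$ close to $U$. Hence the flow is uniformly accelerating, with $-c<u_n<0$ at the entrance and $u_n>c$ at the exit. Its Mach number $M$ satisfies $\p_tM^2>0$, with $M<1$ at $t=0$ and $M>1$ at $t=L$. By the implicit function theorem the sonic set is a $C^1$ graph over $\overline\E$. Uniqueness follows from Theorem \ref{T1}. \qed

\section{Examples and the sharpness of the assumptions}\label{s5}

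In this section $\varphi$, $\psi$, $q$ and $\theta$ denote the potential, the stream function, the speed and the angle of a plane flow.

\begin{example}\label{ringleb}
Let $W=0$ and $1<\ga<3$. Ringleb's exact flow \cite{Ri} is given by $\psi=\sin\theta/q$ and $\varphi=\cos\theta/(\rho q)$. Differentiating $\psi^2+\rho^2\varphi^2=q^{-2}$ gives
\[
q_\varphi=-\frac{\rho^2q^3\varphi}{1-M^2\cos^2\theta}.
\]
On the streamline $\psi=1/k$, the speed tends to $k$ as $\varphi\to0$. The denominator is positive there if $k<k_*:=4\sqrt{(\ga-1)B_0}/(\ga+1)$. Choose $c_*<k_1<k_2<k_*$. For small $\eta>0$, the region
\[
1/k_2<\psi<1/k_1,\qquad -1/\eta<\varphi<-\eta
\]
is then a uniformly accelerating transonic nozzle as in Theorem \ref{T4}. The flow in it turns through almost a right angle. For $\ga=7/5$, the exit Mach numbers can cover almost all of $(1,5/2)$.

Regarded as a flow in $\R^3$, it has a form $\mc S$ with eigenvalues $\bar M^2a$ and $a$. So all four theorems apply to its three dimensional stream tubes, with any smooth cross section.
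\end{example}

\begin{proposition}\label{sharp}
Let $d=2$ and $W=0$, and let the flow be as in Theorem \ref{T4}. For every $\epsilon>0$, the problem with $p_r=\bar p+\epsilon$ has infinitely many admissible weak solutions.
\end{proposition}

\begin{proof}
Let $\Lambda=\rho/\sqrt{M^2-1}$ and $\vartheta(q)=\int_{c_*}^q\sqrt{M^2-1}\,dq/q$. Supersonic lossless plane flow is governed by
\[
\p_\varphi r_\pm=\pm\Lambda\,\p_\psi r_\pm,\qquad r_\pm=\theta\pm\vartheta(q).
\]
Let $\psi=\psi_1$ be the wall on the left of the flow, and let $x_\eta$ be its point with $\varphi=L-\eta$. Start from the given flow on $\varphi=L-\eta$, and replace the condition on this wall by $q=Q(x_\eta)$. This prescribes the incoming invariant $r_+$ in terms of $r_-$. The local theory of strictly hyperbolic systems \cite{LY} gives a Lipschitz solution near $x_\eta$ for $\varphi\le L+\eta$, with bounds uniform in small $\eta$. By finite propagation speed, it agrees with the given flow outside an $O(\eta)$ neighborhood of $x_\eta$.

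The invariant $r_-$ is carried from the initial line to $\psi=\psi_1$ along characteristics whose slope is $\Lambda(x_\eta)+O(\eta)$. Since $\vartheta$ is constant on $\psi=\psi_1$, there we have
\[
\theta_\varphi=\p_\varphi r_-=\big(\bar\theta_\varphi-\bar\vartheta_\varphi\big)(x_\eta)+O(\eta).
\]
Here $\bar\vartheta_\varphi$ has a positive lower bound, because $a>0$. Return to the physical plane by $dx_1+i\,dx_2=q^{-1}e^{i\theta}(d\varphi+i\,d\psi/\rho)$. The new boundary streamline is tangent to the wall at $x_\eta$ and has smaller signed curvature. So it bends into the nozzle and reaches the exit.

Fill the gap between this streamline and the wall with the state $(\bar\rho(x_\eta),0,\bar p(x_\eta))$. The pressure is continuous across the streamline, so the result is a weak solution, and it satisfies \eqref{adm}. At the exit, $u_n>c$ outside the gap, while $u=0$ and $p\le\bar p+C\eta$ inside it. Every sufficiently small $\eta>0$ thus gives a different admissible solution.
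\end{proof}

\begin{example}\label{two}
Consider one dimensional isentropic flows in $(-1,3)\times\E$ with $\rho u_1=1$. Where they are smooth, they satisfy $H(u_1)=B+W(x_1)$, with
\[
H(u)=\tfrac12u^2+\tfrac\ga{\ga-1}u^{1-\ga}.
\]
The function $H$ has a nondegenerate minimum at the sonic speed. Let $B_0$ be this minimum value, and take $W=x_1^2$ on $[-1,1]$. There is then a smooth flow on $[-1,1]$ that passes from subsonic to supersonic at $x_1=0$. A normal shock at $x_1=1$ would lower $B$ to $B_0-w$ for some $0<w<1$.

Continue $W$ smoothly so that $W\ge w$ on $[1,3]$, with equality only at a nondegenerate minimum $x_1=2$. The smooth flow stays supersonic up to the exit. The flow with the shock becomes sonic again at $x_1=2$ and also leaves supersonically. Both are admissible for every $p_r$. This is the familiar behavior of a duct with two throats. It shows that a smooth transonic flow need not be unique if it decelerates somewhere.
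\end{example}

\section{Appendix: the regularity at the rim of the entrance}

We use the local $L^r$ theory of elliptic equations \cite{ADN,Gr}, for $2\le r<\infty$, in the interior and near smooth parts of the boundary. In particular, let $A$ be symmetric, uniformly elliptic and Lipschitz. Then a weak solution of $\dv(A\na w+H)=f$, with $H\in W^{1,r}$, $f\in L^r$ and the natural boundary condition, is locally in $W^{2,r}$, with the corresponding estimate.

\begin{lemma}\label{rim}
If $f\in W^{1,4}(D)$, then every weak solution of \eqref{lin} satisfies
\[
\|\phi\|_{W^{3,4}(D\cap\{t<3\ell\})}\le C\big(\|f\|_{W^{1,4}}+\|\phi\|_{H^1}\big).
\]
\end{lemma}

\begin{proof}
The operator is elliptic for $t\le4\ell$ and has $C^1$ coefficients in nondivergence form. So the estimate is standard away from the rim. All statements below are local near the rim, and each comes with an estimate.

Write $\dv V=f_0$, where $V=A\na\phi$ and $f_0=f-b\cdot\na\phi$. Reflect across $t=0$, extending $\phi$, $f_0$ and $A^{0i}$ oddly and the other coefficients evenly. By (A3) the extended matrix is Lipschitz, and the rim now lies in a smooth part of the boundary. Hence $\phi\in H^2$, so $f_0\in L^4$ and $\phi\in W^{2,4}$. Since $b\in W^{1,4}$, it follows that $f_0\in W^{1,4}$.

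We have $V^i=0$ at $t=0$ and $V\cdot\nu=0$ on $S$. So for smooth $\zeta$ supported near the rim, not necessarily zero on the boundary,
\[
\int_DV_t\cdot\na\zeta=\int_D\big(V^0_t\zeta_t-V^i\zeta_{it}\big)=\int_Df_0\,\zeta_t .
\]
Thus $w=\phi_t$ is a weak solution of $\dv(A\na w+H)=0$ with the natural condition on both faces, where $H=A_t\na\phi-f_0e_0\in W^{1,4}$.

By the trace theorem there is $w_1\in W^{2,4}$ with $w_1=0$ and $\p_tw_1=-H^0/A^{00}$ at $t=0$. Then $w-w_1$ solves the same problem with $H$ replaced by $H_1=H+A\na w_1$, and $H_1^0=0$ at $t=0$. Extend $w-w_1$ and $H_1^i$ evenly, $H_1^0$ oddly, and $A$ as before. The extension of $H_1$ is in $W^{1,4}$, so $w\in W^{2,4}$.

Finally, on a.e.\ cross section,
\[
A^{ik}\phi_{ik}=f-(\dv A^\circ)\cdot\na\phi-A^{00}w_t-2A^{0i}w_i,\qquad g^{ik}\nu_i\phi_k=0\ \text{ on }\p\E .
\]
The right side is in $L^4_tW^{1,4}_y$, and the coefficients $A^{ik}$ are $C^1$. The $W^{3,4}$ estimate on the cross sections bounds $\na_y^3\phi$ in $L^4$. All other third derivatives of $\phi$ are second derivatives of $w$.
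\end{proof}

\begin{thebibliography}{99}
\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions I, Comm. Pure Appl. Math. 12 (1959), 623--727.
\bibitem{An} G. Anzellotti, Pairings between measures and bounded functions and compensated compactness, Ann. Mat. Pura Appl. 135 (1983), 293--318.
\bibitem{BDX} M. Bae, B. Duan, C. Xie, Classical solutions to a mixed-type PDE with a Keldysh-type degeneracy and accelerating transonic solutions to the Euler--Poisson system, arXiv:2505.16354.
\bibitem{Be} L. Bers, Mathematical Aspects of Subsonic and Transonic Gas Dynamics, Wiley, 1958.
\bibitem{CF} R. Courant, K. O. Friedrichs, Supersonic Flow and Shock Waves, Interscience, 1948.
\bibitem{Da} C. M. Dafermos, The second law of thermodynamics and stability, Arch. Rational Mech. Anal. 70 (1979), 167--179.
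\bibitem{Di} R. J. DiPerna, Uniqueness of solutions to hyperbolic conservation laws, Indiana Univ. Math. J. 28 (1979), 137--188.
\bibitem{F45} F. Frankl, To the theory of the Laval nozzle, Izv. Akad. Nauk SSSR Ser. Mat. 9 (1945), 387--422.
\bibitem{F59} F. I. Frankl, An existence theorem for a weak solution and first approximation of the direct problem in the theory of the plane-parallel Laval nozzle, Izv. Vyssh. Uchebn. Zaved. Mat. (1959), no.~6, 192--201.
\bibitem{Fr} K. O. Friedrichs, Symmetric positive linear differential equations, Comm. Pure Appl. Math. 11 (1958), 333--418.
\bibitem{Gr} P. Grisvard, Elliptic Problems in Nonsmooth Domains, Pitman, 1985.
\bibitem{Hi} R. Hill, On Inoue's hydrodynamical analogy for the state of stress in a plastic solid, J. Mech. Phys. Solids 2 (1954).
\bibitem{K00} A. G. Kuz'min, Solvability of a boundary value problem for transonic flow in a nozzle, Z. Anal. Anwendungen 19 (2000), 729--746.
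\bibitem{K02} A. G. Kuz'min, Boundary-Value Problems for Transonic Flow, Wiley, 2002.
\bibitem{LY} T.-T. Li, W.-C. Yu, Boundary Value Problems for Quasilinear Hyperbolic Systems, Duke Univ. Math. Series V, 1985.
\bibitem{Li} J.-L. Lions, \'Equations diff\'erentielles op\'erationnelles et probl\`emes aux limites, Springer, 1961.
\bibitem{LMP} D. Lupo, C. S. Morawetz, K. R. Payne, On closed boundary value problems for equations of mixed elliptic-hyperbolic type, Comm. Pure Appl. Math. 60 (2007), 1319--1348.
\bibitem{OS} M. Ohnawa, M. Suzuki, Asymptotic stability of transonic steady nozzle flows, arXiv:2610.33951.
\bibitem{Ri} F. Ringleb, Exakte L\"osungen der Differentialgleichungen einer adiabatischen Gasstr\"omung, Z. Angew. Math. Mech. 20 (1940), 185--198.
\bibitem{Sh} \`E. G. Shifrin, On uniqueness ``in the large'' of the direct problem for the Laval nozzle, USSR Comput. Math. Math. Phys. 18 (1978), no.~2, 194--197.
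\bibitem{WaX} C. Wang, Z. Xin, Smooth transonic flows in de Laval nozzles, arXiv:1304.2473.
\bibitem{WX23} S. Weng, Z. Xin, Smooth transonic flows with nonzero vorticity to a quasi two dimensional steady Euler flow model, arXiv:2309.07468.
\bibitem{WX24} S. Weng, Z. Xin, Some three dimensional smooth transonic flows for the steady Euler equations with an external force, arXiv:2404.18110.
\bibitem{WY} S. Weng, W. Yang, Three-dimensional smooth transonic spiral flows with nontrivial vorticity in annular cylinders, arXiv:2612.12721.
\bibitem{YH} H. Yuan, Y. He, Transonic potential flows in a convergent--divergent approximate nozzle, arXiv:0802.2324.
\end{thebibliography}

\end{document}
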